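\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bth}{\boldsymbol{\theta}}
\newcommand{\eps}{\varepsilon}
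\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\SL}{SL}

\title{Prime Numerators in Zaremba's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\allowdisplaybreaks

\begin{document}

\begin{abstract}
Zaremba's conjecture, recently proved by Shkredov and Zhang, asserts that every integer $q\ge2$ is the denominator of a reduced fraction whose partial quotients are bounded by an absolute constant. We prove that the numerator can be chosen to be a prime $p<q$ for all but $O(N^{1-c})$ denominators $q\le N$. In particular, infinitely many quotients of two primes have absolutely bounded partial quotients. The same holds for numerators in any set that is not too sparse in short intervals, such as the primes with Sato--Tate angle in a given range.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A reduced fraction $a/q\in(0,1)$ has a unique continued fraction expansion $[a_1,\ldots,a_k]$ with $a_k\ge2$. Let $M(a/q)$ be the largest of the partial quotients $a_i$. Zaremba's conjecture \cite{Zaremba}, which arose in numerical integration, asserts that there is an absolute constant $A$ with
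\begin{equation}\label{eq:zaremba}
\min_{(a,q)=1}M(a/q)\le A
\end{equation}
for every $q\ge2$. For prime $q$, Korobov \cite{Korobov} had already bounded the left side by $O(\log q)$. In 2011, Bourgain and Kontorovich \cite{BK} used the circle method to prove \eqref{eq:zaremba} for almost all $q$. Their published bound for $A=50$ is
\[
\#\{q\le N:\eqref{eq:zaremba}\text{ fails}\}\ll N^{1-c/\log\log N}.
\]
Huang \cite{Huang} obtained density one with $A=5$, and Magee, Oh, and Winter \cite{MOW} improved the exceptional set to $O(N^{1-c})$. In 2026, Shkredov \cite{Shkredov} proved \eqref{eq:zaremba} for all prime $q$, and Zhang \cite{Zhang} extended the argument to all $q$.

Our subject is the arithmetic of the numerators. Bourgain and Kontorovich \cite{BK} found infinitely many primes $q$ having a primitive root $a$ with $M(a/q)\le51$. The affine sieve of Bourgain, Gamburd, and Sarnak \cite{BGS1,BGS2} produces fractions with bounded partial quotients for which $aq$ has boundedly many prime factors. Given $\cA\subseteq\N$, we consider the counting function
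\[
Z_{\cA}(q;A):=\#\{a\in\cA: a<q,\ (a,q)=1,\ M(a/q)\le A\}.
\]
The basic case is the set $\PP$ of primes. Can the numerator in \eqref{eq:zaremba} be prime? Can the numerator and the denominator be prime together? The second question is the continued fraction form of the problem of prime points on thin orbits raised in \cite{BGS1}. We know of no result in the literature that gives even infinitely many such fractions.

The difficulty is sparsity. Only $O(N^{2-\delta})$ pairs $a<q\le N$ satisfy $M(a/q)\le A$, where $\delta=\delta(A)>0$ \cite{Hensley}. The circle method in \cite{BK} succeeds because the projection of this set to one coordinate is dense, and that advantage is lost when both coordinates are restricted. We prove the following theorem.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$, there are constants $A=A(\eps)$ and $c=c(\eps)>0$ such that
\[
Z_{\PP}(q;A)\ge q^{1-\eps}
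\]
for all but $O_\eps(N^{1-c})$ integers $q\le N$.
\end{theorem}

The exceptional set is much smaller than the set of primes, so the prime number theorem answers the second question.

\begin{corollary}\label{cor:twoprimes}
There are absolute constants $A$ and $c>0$ such that, for all but $O(N^{1-c})$ primes $q\le N$, some prime $p<q$ satisfies $M(p/q)\le A$.
\end{corollary}

We expect that every large $q$ has a prime numerator, but we do not prove this. The constant $A$ is effective and large, and we have not computed it.

The only property of the primes that we use is that they occur in short intervals. Theorem \ref{thm:general} in Section \ref{sec:overview} treats general sets $\cA$, and Theorem \ref{thm:ST} applies it to primes with prescribed Sato--Tate angles.

As in \cite{BK}, we factor the matrices attached to continued fractions and use the Cauchy--Schwarz inequality to replace a thin set by a full box. With two coordinates, this leaves a correlation of four linear forms in two variables, which Fourier analysis does not control directly. We handle it with a power saving by differencing, in the manner of Gowers \cite{Gowers}, and by using dual functions as in the degree-lowering method of Peluse and Prendiville \cite{PP}. The main term requires a spectral gap for congruence transfer operators. Such gaps go back to Dolgopyat \cite{Dolgopyat}, Naud \cite{Naud}, and \cite{BGS2,MOW}. We need one that holds for every modulus and is uniform in the bound on the partial quotients, so we include a proof.

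\section{Conventions and Notation}\label{sec:notation}

We write $e(t):=e^{2\pi it}$, and $\E_{s\in S}$ denotes the average over a finite set $S$. A function is \emph{$1$-bounded} if its absolute value never exceeds $1$. Vectors $\bv=(v_1,v_2)$ are treated as columns, and $\bv\in\Z^2$ is \emph{primitive} if its coordinates are coprime. We also use the following notation:
\begin{itemize}
\item $|\bv|$ is the sup norm, and $\|\bth\|$ is the distance in this norm from $\bth$ to the nearest integer point;
\item $\cC(X):=\{\bv\in\Z^2:0<v_1<v_2\le X\}$;
\item $\widehat\Phi(\bth):=\sum_{\bv}\Phi(\bv)e(\bth\cdot\bv)$ for finitely supported $\Phi$ on $\Z^2$, and similarly on $\Z$;
\item $\Delta_hf(v):=f(v+h)\overline{f(v)}$ for a function $f$ on $\Z$;
\item $\cB(\Phi;f_1,f_2):=\sum_{\bv}\Phi(\bv)f_1(v_1)f_2(v_2)$.
\end{itemize}

Let $\Gamma:=\SL_2(\Z)$. For $g=\mat abcd$, put
\[
gy:=\frac{ay+b}{cy+d},\qquad j(g,y):=cy+d,\qquad y_g:=\frac bd,\qquad y_g^*:=\frac cd,\qquad d_g:=d.
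\]
Then $j(gg',y)=j(g,g'y)j(g',y)$, and the derivative of $y\mapsto gy$ is $j(g,y)^{-2}$ when $\det g=1$.

Implied constants are absolute unless a subscript indicates otherwise. The letter $B$ always denotes an integer exceeding a suitable absolute constant.

\section{A Prefix-Free Family of Words}\label{sec:words}

To a nonempty word $(a_1,\ldots,a_{2k})$ of positive integers we attach the matrix
\[
g=\begin{pmatrix}0&1\\1&a_1\end{pmatrix}\cdots\begin{pmatrix}0&1\\1&a_{2k}\end{pmatrix},
\]
for which $y_g=[a_1,\ldots,a_{2k}]$ and $y_g^*=[a_{2k},\ldots,a_1]$. Every rational number in $(0,1)$ has exactly one expansion of even length. Hence these words correspond bijectively to
\[
\Gamma^+:=\left\{\mat abcd\in\Gamma:0<b<d,\ 0<c<d\right\},
\]
and either of $y_g$ and $y_g^*$ determines $g\in\Gamma^+$. The entries of $g$ and the letters of its word all lie in $[1,d_g]$. Define
\[
\cG:=\{g\in\Gamma^+:B/2<d_g\le B\},
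\]
and let $\cG^n$ be the set of products of $n$ elements of $\cG$.

\begin{lemma}\label{lem:words}
The following statements hold for every $n\ge1$.
\begin{enumerate}
\item The images of $(0,1)$ under $g_1\cdots g_n$, for distinct $n$-tuples of elements of $\cG$, are disjoint subintervals of $(0,1)$. Moreover,
\[
20^{-n}(2B)^{2n}\le|\cG^n|=|\cG|^n\le(2B)^{2n}.
\]
\item If $\xi\in\cG^n$ and $y\in[0,1]$, then $(B/2)^n\le j(\xi,y)\le(2B)^n$.
\item If $J$ is an interval with $|J|\ge(2B)^{-2n}$, then the proportion of $\xi\in\cG^n$ with $y_\xi\in J$ is at most $2\cdot20^n|J|$. The same is true for $y_\xi^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
The images of $(0,1)$ under two elements of $\Gamma^+$ are disjoint unless one word is a prefix of the other. If $g\in\cG$ and $g'\in\Gamma^+$, then $d_{gg'}\ge2d_g>B$, so no word of $\cG$ is a proper prefix of another. Disjointness follows by induction on $n$. Since $|\cG|=\sum_{B/2<d\le B}\varphi(d)\sim9B^2/(4\pi^2)$, we have $B^2/5\le|\cG|\le B^2$. This proves (1).

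Statement (2) follows from the case $n=1$ and the cocycle relation for $j$. For (3), the numbers $y_\xi$ are distinct fractions with denominators at most $(2B)^n$. They are therefore $(2B)^{-2n}$-separated, and $J$ contains at most $2(2B)^{2n}|J|$ of them. The same applies to $y_\xi^*$.
\end{proof}

For a function $\Phi$ on $\Z^2$, define
\[
(\cT\Phi)(\bv):=\sum_{g\in\cG}\Phi(g^{-1}\bv).
\]
The first two parts of Lemma \ref{lem:words} give the following consequence.

\begin{corollary}\label{cor:bounded}
If $\Phi$ is $1$-bounded and supported on $\cC(X)$, then $\cT^n\Phi$ is $1$-bounded and supported on $\cC((2B)^nX)$.
\end{corollary}

The next theorem is the technical core of the paper. It says that if $\widehat\Phi$ is small on the major arcs, then $\cT^n\Phi$ is nearly orthogonal to every product $f_1(v_1)f_2(v_2)$. Its proof occupies Section \ref{sec:bilinear}.

\begin{theorem}\label{thm:bilinear}
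There is an absolute constant $c_1\in(0,1)$ with the following property. Let $\tau>0$, and let $x$ be sufficiently large in terms of $B$ and $\tau$. Suppose that $T=(2B)^n$ satisfies $x^\tau\le T\le x^{1/4}$, and put $X:=x/T$. Let $\Phi$ be $1$-bounded and supported on $\cC(X)$. Assume that $|\widehat\Phi(\bth)|\le X^2/T$ whenever
\begin{equation}\label{eq:major}
\|r\bth\|\le T^3/X\quad\text{for some integer }1\le r\le2T^2.
\end{equation}
Then, for all $1$-bounded functions $f_1,f_2$ on $\Z$,
\[
|\cB(\cT^n\Phi;f_1,f_2)|\le x^2T^{-c_1}.
\]
\end{theorem}

\section{Overview of Proof}\label{sec:overview}

We construct a weight supported on fractions with bounded partial quotients, together with a smoothed model of it. Theorem \ref{thm:bilinear} then lets us count numerators in the model.

\subsection{A Weight and Its Model}

Fix $\eta,\eps\in(0,1)$, and set
\[
\tau:=\eta/10^6,\qquad \kappa:=\min\{c_1\tau/20,\ \eps/10\}.
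\]
Choose $B$ so large that also $(B/2)^\kappa\ge20$, and put $A:=4B^2$. In this section and the next, $N$ is sufficiently large in terms of $\eta$ and $\eps$. Let $n$ be the least integer with $(2B)^n\ge N^\tau$, and define
\[
T:=(2B)^n,\qquad x:=N^{1+2\kappa},\qquad X:=x/T,\qquad L:=\lfloor X/T^5\rfloor,
\]
\[
\cM:=\{m\ge1:(B/2)^{m+n}\le N\le(2B)^{m+n+3}\}.
\]
We have $20^n\le N^\kappa$, and every $m\in\cM$ satisfies
\begin{equation}\label{eq:msize}
20^{m+n}\le N^\kappa,\qquad N^{1/2}\le N^{-4\kappa}X\le(B/2)^m,\qquad 4B^2(2B)^m\le X/2.
\end{equation}

Our weights are
\[
\beta(\bw):=\sum_{m\in\cM}\ \sum_{B\le z\le4B^2}\frac1z\,\E_{\xi\in\cG^m}\1_{\bw=\xi(1,z)},
\qquad \mu:=|\cG|^{-n}\cT^n\beta.
\]
Thus $\mu$ is given by the formula for $\beta$ with $\cG^{m+n}$ in place of $\cG^m$. Every $\bv$ in the support of $\beta$ or $\mu$ is primitive, and the expansion of $v_1/v_2$ is the word of $\xi$ followed by $z$. In particular, $M(v_1/v_2)\le A$.

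If $\beta(\bw)\ne0$, then $N^{-4\kappa}X\le w_2\le X/2$ by \eqref{eq:msize}. The first two partial quotients of $w_1/w_2$ are at most $B$, so this ratio is at distance at least $1/(B+2)$ from $0$ and from $1$. Hence the real square $Q(\bw):=\bw+[-L,L]^2$ lies in the region $0<v_1<v_2\le X$. We define the model
\[
\beta^\sharp(\bv):=\frac{\pi^2}{6(2L+1)^2}\,\1_{\bv\text{ primitive}}\sum_{\bw}\beta(\bw)\1_{\bv\in Q(\bw)}.
\]
Both $\beta$ and $\beta^\sharp$ are supported on $\cC(X)$. By Lemma \ref{lem:words}(1), the map $\xi\mapsto\xi(1,z)$ is injective on $\cG^m$, and $|\cG|^{-m}\ll_BT^2N^{-2+\kappa}$ for $m\in\cM$. Since $|\cM|\le\log N$, it follows that
\begin{equation}\label{eq:sup}
\sum_{\bw}\beta(\bw)\ll_B\log N,\qquad 0\le\beta,\beta^\sharp\le W,\qquad\text{where }W:=T^2N^{-2+2\kappa}.
\end{equation}

\subsection{Prime Numerators}

We need two propositions about these weights, both proved in Section \ref{sec:props}. The first compares the weight with its model on the major arcs.

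\begin{proposition}\label{prop:major}
If $\bth$ satisfies \eqref{eq:major}, then $|\widehat\beta(\bth)-\widehat{\beta^\sharp}(\bth)|\le1/T$.
\end{proposition}

The second shows that $\mu$ gives its share of mass to each short range of denominators.

\begin{proposition}\label{prop:radial}
If $N\le q\le2N$, then
\[
\sum_{|\log(v_2/q)|\le T^{-5}}\mu(\bv)\gg T^{-5}.
\]
\end{proposition}

From these we deduce a general form of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:general}
For all $\eta,\eps\in(0,1)$, there are $A$ and $\kappa>0$ such that the following holds for every $\cA\subseteq\N$. Call $q$ \emph{well supplied} if each interval $J\subseteq(0,q)$ with $|J|\ge q^{1-\eta}$ contains at least $q^{-\kappa}|J|$ elements of $\cA$ coprime to $q$. Then
\[
Z_{\cA}(q;A)\ge q^{1-\eps}
\]
for all but $O_{\eta,\eps}(N^{1-\kappa})$ of the well supplied $q\le N$.
\end{theorem}

\begin{proof}
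Take $A$ and $\kappa$ as above. Let $\mathcal E$ be the set of well supplied $q\in[N,2N]$ with $Z_{\cA}(q;A)<q^{1-\eps}$. By dyadic summation, it is enough to show that $|\mathcal E|\ll N^{1-\kappa}$ for large $N$.

Fix $q\in\mathcal E$. Let $\xi=\mat abcd\in\cG^n$ and $\beta(\bw)\ne0$, and suppose that $\bv:=\xi\bw$ satisfies $|\log(v_2/q)|\le T^{-5}$. Since $d\ge4^{-n}T\ge N^{-\kappa}T$, we have
\[
|q-v_2|\le4NT^{-5}\le dL/2.
\]
For real $t$ with $|t|\le L/2$, the number $t':=(q-v_2-ct)/d$ therefore satisfies $|t'|\le L$. Also,
\[
\xi\big(\bw+(t,t')\big)=\Big(v_1+\frac{b(q-v_2)+t}{d},\ q\Big).
\]
Thus $\xi Q(\bw)$ contains $J\times\{q\}$ for an interval $J\subseteq(0,q)$ of length $L/d\ge L/T\ge q^{1-\eta}$. This interval contains at least $q^{-\kappa}L/T$ elements $k\in\cA$ coprime to $q$, and for each of them $\xi^{-1}(k,q)$ is a primitive point of $Q(\bw)$. Summing over $\xi$ and $\bw$ and applying Proposition \ref{prop:radial}, we obtain
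\[
\sum_{k\in\cA}\cT^n\beta^\sharp(k,q)\gg\frac1{L^2}\cdot|\cG|^nT^{-5}\cdot\frac{N^{-\kappa}L}{T}\gg T^2N^{-1-4\kappa}.
\]
On the other hand, Corollary \ref{cor:bounded} and \eqref{eq:sup} give
\[
\sum_{k\in\cA}\cT^n\beta(k,q)\le WZ_{\cA}(q;A)\ll T^2N^{-1-8\kappa}.
\]

The function $\Phi:=(\beta^\sharp-\beta)/W$ is $1$-bounded. As $WX^2\ge1$, Proposition \ref{prop:major} shows that it satisfies the hypothesis of Theorem \ref{thm:bilinear}, which we apply with $\tau/2$ in place of $\tau$. Hence
\[
|\mathcal E|\,T^2N^{-1-4\kappa}\ll W\cB(\cT^n\Phi;\1_{\cA},\1_{\mathcal E})\le Wx^2T^{-c_1}\le T^2N^{6\kappa-c_1\tau}.
\]
Since $c_1\tau\ge20\kappa$, this gives $|\mathcal E|\ll N^{1-10\kappa}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By the prime number theorem in short intervals \cite{Huxley2}, for large $q$ every interval $J\subseteq(0,q)$ with $|J|\ge q^{2/3}$ contains $\gg|J|/\log q$ primes. Only $O(\log q)$ of them divide $q$. Thus every large $q$ is well supplied for $\cA=\PP$ and $\eta=1/3$, and Theorem \ref{thm:general} applies.
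\end{proof}

\subsection{Sato--Tate Numerators}

Let $f$ be a non-CM holomorphic cuspidal newform of even weight $k\ge2$ and trivial nebentypus. For $p$ not dividing the level, write its $p$-th coefficient as $2p^{(k-1)/2}\cos\theta_p$ with $\theta_p\in[0,\pi]$. For an interval $I\subseteq[0,\pi]$ of positive length, let $\PP(f,I)$ be the set of such $p$ with $\theta_p\in I$.

\begin{theorem}\label{thm:ST}
Theorem \ref{thm:main} remains true with $\PP(f,I)$ in place of $\PP$, if the constants may also depend on $f$ and $I$. Consequently, for any two such pairs $(f,I)$ and $(f',I')$, there are infinitely many fractions $p/q$ with uniformly bounded partial quotients, $p\in\PP(f,I)$, and $q\in\PP(f',I')$.
\end{theorem}

\begin{proof}
Lemke Oliver and Thorner \cite[Theorem 1.8 and the remarks after it]{LOT} proved that, if the symmetric powers of $f$ are automorphic, then there is $\delta>0$ such that
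\[
\sum_{\substack{y<p\le y+h\\ p\in\PP(f,I)}}\log p\asymp_{f,I}h
\qquad(y\text{ large},\ y^{1-\delta}\le h\le y).
\]
The automorphy was proved by Newton and Thorne \cite{NT}. So every large $q$ is well supplied for $\eta=\delta/2$, and the first assertion follows from Theorem \ref{thm:general}. The second follows because $\PP(f',I')$ has $\gg_{f',I'}N/\log N$ elements up to $N$.
\end{proof}

\subsection{Structure of the Paper}

Three results remain to be proved. Section \ref{sec:props} derives Propositions \ref{prop:major} and \ref{prop:radial} from a spectral gap, which is established in Section \ref{sec:transfer}. Section \ref{sec:bilinear} proves Theorem \ref{thm:bilinear} and is independent of Sections \ref{sec:overview}--\ref{sec:transfer}.

\section{Proof of the Equidistribution Propositions}\label{sec:props}

Let $\rho$ be a unitary representation of $\Gamma$ on a finite-dimensional space $\mathcal H$, trivial on some principal congruence subgroup. For $t\in\R$ and a $C^1$ function $h:[0,1]\to\mathcal H$, define
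\[
\cL_th(y):=\E_{g\in\cG}\,j(g,y)^{it}\rho(g)^{-1}h(gy),
\qquad
\|h\|_{(t)}:=\|h\|_\infty+\frac{\|h'\|_\infty}{1+|t|}.
\]
The iterate $\cL_t^m$ is given by the same formula with $\cG^m$ in place of $\cG$. Put $t_0:=B^{1/150}$.

\begin{theorem}\label{thm:gap}
Suppose that $|t|\ge t_0$, or that $\rho$ has no nonzero invariant vector. Then, uniformly in $\rho$, $t$, and $m\ge1$,
\[
\|\cL_t^mh\|_\infty\ll_B(1+|t|)(B/2)^{-m/4000}\|h\|_{(t)}.
\]
\end{theorem}

We assume this theorem for the rest of the section. By \eqref{eq:msize}, its decay factor is at most $N^{-1/8000}$ when $m\in\cM$.

\begin{proof}[Proof of Proposition \ref{prop:major}]
Write $\bth=\bs/r+\bu/X$ with $\bs\in\Z^2$, $r\le2T^2$, and $|\bu|\le T^3$. Let $V_r$ be the set of $\bv$ modulo $r$ with $\gcd(v_1,v_2,r)=1$, and put $\mathfrak c:=\E_{\bv\in V_r}e(\bs\cdot\bv/r)$. We show that both Fourier coefficients equal
\begin{equation}\label{eq:common}
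\mathfrak c\,\widehat\beta(\bu/X)+O_B(T^{-2}\log N).
\end{equation}

We begin with the model. We have $|V_r|=r^2\prod_{p\mid r}(1-p^{-2})$. By M\"obius inversion over the common divisors of the coordinates, all of which are at most $X$, each class in $V_r$ contains
\[
\frac{6(2L+1)^2}{\pi^2|V_r|}+O(X\log X)
\]
primitive points of $Q(\bw)$. On this square, $e(\bu\cdot\bv/X)=e(\bu\cdot\bw/X)+O(T^{-2})$. Since $r^2X(\log X)/L^2\ll T^{-2}$, the estimate \eqref{eq:common} for $\widehat{\beta^\sharp}(\bth)$ follows from \eqref{eq:sup}.

For $\widehat\beta(\bth)$, we must bound
\[
S:=\sum_{\bw}\beta(\bw)\phi(\bw)e(\bu\cdot\bw/X),\qquad\text{where }\phi(\bw):=e(\bs\cdot\bw/r)-\mathfrak c.
\]
Let $\mathcal H\subseteq\ell^2(V_r)$ be the space of functions of mean zero, on which $\rho(g)$ acts by composition with $g^{-1}$. The action of $\Gamma$ on $V_r$ is transitive, so $\rho$ has no nonzero invariant vector. The function $\phi$ lies in $\mathcal H$ and has norm at most $r$.

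Choose a smooth function $\chi$ that equals $1$ on $[-\log N,0]$, is supported on $[-\log N-1,1]$, and has derivatives of order at most three bounded by $O(1)$. Put
\[
h_t(y):=\frac1{2\pi}\int_{\R}\chi(s)\,e\big((u_1y+u_2)\exp s\big)\exp(-its)\,ds.
\]
Three integrations by parts give $\|h_t\|_{(t)}\ll T^{12}(1+|t|)^{-3}\log N$. On the support of $\beta$, Fourier inversion gives
\[
e(\bu\cdot\bw/X)=\int_{\R}h_t(w_1/w_2)(w_2/X)^{it}\,dt.
\]
If $\bw=\xi(1,z)$, then $w_1/w_2$ is the image of $1/z$ under $\xi$, and $w_2=zj(\xi,1/z)$. Therefore
\[
S=\sum_{m\in\cM}\ \sum_{B\le z\le4B^2}\frac1z\int_{\R}(z/X)^{it}\big[\cL_t^m(h_t\phi)(1/z)\big](1,z)\,dt.
\]
Theorem \ref{thm:gap} yields $S\ll_BT^{14}N^{-1/8000}(\log N)^2$. This is $O(T^{-2})$ because $\tau\le10^{-6}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:radial}]
Let $\nu$ be the image of $\mu$ under $\bv\mapsto\log v_2$. We first show, with absolute constants, that every interval $J$ with $|J|\ge10/B$ satisfies
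\begin{equation}\label{eq:coarse}
\nu(J)\ll|J|,\qquad\text{and}\qquad\nu(J)\gg|J|\ \text{ if }J\subseteq[\log(N/2),\log(4N)].
\end{equation}
By subdividing, we may assume that $|J|\le1/4$. Choose $g_1,g_2,\ldots\in\cG$ independently and uniformly, and put $\xi_k:=g_k\cdots g_1$ and $s_k:=\log j(\xi_k,0)$. The increments of $s_k$ lie in $[\log(B/2),\log(2B)]$. For $\bv=\xi_k(1,z)$ with $z\ge B$, we have
\[
0\le\log v_2-s_k-\log z\le1/B.
\]
Fix the sequence $(g_i)$. Since $\log z$ ranges over an interval of length $\log(4B)$, only $O(1)$ values of $k$ can give $\log v_2\in J$. For each of them, the relevant $z$ satisfy $\sum1/z\ll|J|$. This gives the upper bound.

For the lower bound, choose $k$ so that the left endpoint of $J-s_k$ lies in $[\log B,\log(2B^2)]$. The integers $z\in[B,4B^2]$ with $\log v_2\in J$ then satisfy $\sum1/z\ge|J|-3/B$. For these $z$, we have $N/2\le v_2\le4N$ and $z(B/2)^k\le v_2\le z(2B)^k$, so $k-n\in\cM$. Averaging over $(g_i)$ proves \eqref{eq:coarse}.

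We now pass to the scale $\ell:=T^{-5}$. Theorem \ref{thm:gap}, with $\rho$ trivial and $h=1$, gives
\begin{equation}\label{eq:nuhat}
\int\exp(its)\,d\nu(s)\ll_B|t|N^{-1/8000}\log N\qquad(|t|\ge t_0).
\end{equation}
Fix a smooth $\psi\ge0$ of integral $1$ supported on $[-1,1]$, and let $\omega$ be the convolution of $\nu$ with $\ell^{-1}\psi(s/\ell)$. Fix a real Schwartz function $K$ with $\int K(s)\exp(its)\,ds=1$ for $|t|\le1$, and let $\omega_0$ be the convolution of $\omega$ with $t_0K(t_0s)$. Fourier inversion and \eqref{eq:nuhat} give
\[
\|\omega-\omega_0\|_\infty\ll_B\ell^{-2}N^{-1/8000}\log N=o(1).
\]
The upper bound in \eqref{eq:coarse}, applied to intervals of length $1/t_0$, gives $\|\omega_0'\|_\infty\ll t_0$. So $\omega$ varies by $O(t_0/B)+o(1)$ on the interval of length $30/B$ centered at $\log q$. By the lower bound in \eqref{eq:coarse}, its mean there is $\gg1$. As $B$ is large, we conclude that $\omega(\log q)\gg1$. Hence $\nu([\log q-\ell,\log q+\ell])\gg\ell$.
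\end{proof}

\section{Transfer Operators}\label{sec:transfer}

This section proves Theorem \ref{thm:gap}. We write $|\cdot|$ for the norm of $\mathcal H$. Differentiating the formula for $\cL_t^mh$ and using Lemma \ref{lem:words}(2), we find that
\begin{equation}\label{eq:LY}
\|\cL_t^mh\|_\infty\le\|h\|_\infty,\qquad
\|\cL_t^mh\|_{(t)}\le2\|h\|_\infty+(B/2)^{-2m}\|h\|_{(t)}.
\end{equation}

\subsection{Large Frequencies}

The argument here is a simple form of Dolgopyat's \cite{Dolgopyat}.

\begin{lemma}\label{lem:large}
Let $|t|\ge t_0$, and let $k$ be least with $(B/2)^k\ge|t|$. Then
\[
\|\cL_t^{3k}h\|_{(t)}\le|t|^{-1/5}\|h\|_{(t)}.
\]
\end{lemma}

\begin{proof}
We have $(B/2)^k\le B|t|\le|t|^{151}$, so $20^k\le|t|^{1/100}$ for large $B$. Assume that $\|h\|_{(t)}=1$, and put $h_1:=\cL_t^kh$. For $\xi\in\cG^k$ and $y\in[0,1]$, we have $|\xi y-y_\xi|\le t^{-2}$. Hence
\[
h_1(y)=\E_{\xi\in\cG^k}(1+y_\xi^*y)^{it}w_\xi+O(1/|t|),
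\]
where the vectors $w_\xi:=d_\xi^{it}\rho(\xi)^{-1}h(y_\xi)$ have norm at most $1$.

For distinct $\alpha,\alpha'\in[0,1]$, the function $\log(1+\alpha y)-\log(1+\alpha'y)$ has a monotone derivative of size at least $|\alpha-\alpha'|/4$ on $[0,1]$. The first derivative test gives
\[
\int_0^1\Big(\frac{1+\alpha y}{1+\alpha'y}\Big)^{it}dy\ll\frac1{|t||\alpha-\alpha'|}.
\]
Expand $\int|h_1|^2$. We use this bound when $|y_\xi^*-y_{\xi'}^*|\ge|t|^{-1/2}$, and Lemma \ref{lem:words}(3) for the other pairs. The result is
\[
\int_0^1|h_1(y)|^2\,dy\ll20^k|t|^{-1/2}.
\]

By \eqref{eq:LY}, $\|h_1'\|_\infty\ll|t|$. Divide $[0,1]$ into intervals of length between $t^{-2}$ and $2t^{-2}$. On each of them $h_1$ varies by $O(1/|t|)$, so Lemma \ref{lem:words}(3) gives
\[
\|\cL_t^kh_1\|_\infty\le\E_{\xi\in\cG^k}|h_1(y_\xi)|+O(1/|t|)
\ll20^k\int_0^1|h_1|+\frac1{|t|}\ll|t|^{-1/4+3/200}.
\]
Applying \eqref{eq:LY} to $k$ further steps completes the proof, since $t_0$ is large.
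\end{proof}

\subsection{Small Frequencies}

Here we count lattice points by means of matrix coefficients, as in \cite{EM}.

\begin{lemma}\label{lem:selberg}
Suppose that $\rho$ has no nonzero invariant vector. For every box $R\subseteq(0,1)^2\times(1/2,1]$, the sum of $\rho(g)$ over $g\in\cG$ with $(y_g,y_g^*,d_g/B)\in R$ has operator norm $O(B^{2-1/18})$.
\end{lemma}

\begin{proof}
Let $G:=\SL_2(\R)$. Let $\Pi$ be the representation of $G$ by right translation on the functions $\Psi:G\to\mathcal H$ that satisfy $\Psi(\gamma g)=\rho(\gamma)\Psi(g)$ and are square integrable on $\Gamma\backslash G$. The coordinates of such a function have mean zero on a congruence quotient of $G$. Selberg's bound $\lambda_1\ge3/16$ \cite{Selberg} implies that $\Pi$ is almost $L^4$. By \cite{CHH}, its matrix coefficients between unit $\mathrm{SO}(2)$-eigenvectors are then $O(\|g\|^{-1/3})$. Summing over $\mathrm{SO}(2)$-types gives
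\begin{equation}\label{eq:decay}
|\langle\Pi(g)\Psi,\Psi'\rangle|\ll\|g\|^{-1/3}\mathcal S(\Psi)\mathcal S(\Psi'),
\end{equation}
where $\|g\|$ is the operator norm and $\mathcal S$ is the first-order $L^2$ Sobolev norm.

Put $\sigma:=B^{-1/18}$. Let $\psi\ge0$ be a standard bump function of integral $1$ supported within distance $\sigma$ of the identity of $G$. For a unit vector $w\in\mathcal H$, the function $\Psi_w(g):=\sum_{\gamma\in\Gamma}\psi(\gamma^{-1}g)\rho(\gamma)w$ satisfies $\mathcal S(\Psi_w)\ll\sigma^{-5/2}$.

The set $\Omega:=\{g\in G:(y_g,y_g^*,d_g/B)\in R\}$ has Haar measure $O(B^2)$, and $\Gamma\cap\Omega$ is the range of summation in the lemma. Unfolding gives
\[
\int_\Omega\langle\Pi(g)\Psi_w,\Psi_{w'}\rangle\,dg
=\sum_{\gamma\in\Gamma}\langle\rho(\gamma)w,w'\rangle\iint\psi(g_1)\psi(g_2)\1_\Omega(g_1^{-1}\gamma g_2)\,dg_1\,dg_2.
\]
By \eqref{eq:decay}, the left side is $O(B^{5/3}\sigma^{-5})$. The double integral lies in $[0,1]$, and it equals $\1_\Omega(\gamma)$ unless $(y_\gamma,y_\gamma^*,d_\gamma/B)$ is within $O(\sigma)$ of the boundary of $R$. Such a $\gamma$ is determined up to $O(1)$ choices by its second column, and also by its second row. So there are $O(\sigma B^2)$ of them. Both errors are $O(B^{2-1/18})$.
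\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
If $|t|\ge t_0$, iterate Lemma \ref{lem:large}. Since $|t|\ge(B/2)^{k/151}$, we get
\[
\|\cL_t^mh\|_\infty\le|t|^{-\lfloor m/(3k)\rfloor/5}\|h\|_{(t)}\le|t|^{1/5}(B/2)^{-m/2265}\|h\|_{(t)}.
\]

Suppose instead that $|t|<t_0$ and that $\rho$ has no nonzero invariant vector. Partition $(0,1)^2\times(1/2,1]$ into $O(B^{3/72})$ boxes of side at most $B^{-1/72}$. Fix $y\in[0,1]$. We have $j(g,y)=d_g(1+y_g^*y)$ and $gy=y_g+O(B^{-2})$. So on each box, $j(g,y)^{it}h(gy)$ differs from a constant vector by $O(t_0B^{-1/72}\|h\|_{(t)})$. Taking adjoints in Lemma \ref{lem:selberg}, we obtain
\[
\|\cL_th\|_\infty\ll\big(B^{3/72-1/18}+t_0B^{-1/72}\big)\|h\|_{(t)}.
\]
For large $B$, \eqref{eq:LY} now gives $\|\cL_t^2h\|_{(t)}\le B^{-1/150}\|h\|_{(t)}$, and the theorem follows by iteration.
\end{proof}

\section{The Bilinear Estimate}\label{sec:bilinear}

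Fix $\eps_0>0$. Throughout this section, $x$ is sufficiently large in terms of $B$ and $\eps_0$, and $0<\delta\le x^{-\eps_0}$. Then $2B$, $\log x$, and the number of divisors of any nonzero integer of size at most $x^2$ are all at most $1/\delta$. We write $U\lesssim V$, or $V\gtrsim U$, if $U\le\delta^{-C}V$ for an absolute constant $C$.

The functions $f_1,f_2$ are $1$-bounded and supported on $[1,x]$, and $F(\bv):=f_1(v_1)f_2(v_2)$.

\subsection{Four Linear Forms}

For a single matrix $\zeta$, quadratic phases can make $F$ correlate with $F\circ\zeta$. The next proposition shows that correlation for many $\zeta$ forces a large Fourier coefficient.

\begin{proposition}\label{prop:inverse}
There is an absolute constant $C_1$ such that the following holds when $\delta^{-C_1}\le H\le x^{1/2}$. Let $\cZ\subseteq\Gamma$ consist of at least $\delta H^2$ matrices, all of whose entries have absolute value in $[\delta H,H]$. Suppose that for each $\zeta\in\cZ$ there is $\bu\in\R^2$ with
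\begin{equation}\label{eq:corr}
\Big|\sum_{\bv\in\Z^2}e(\bu\cdot\bv)F(\bv)\overline{F(\zeta\bv)}\Big|\ge\frac{\delta x^2}{H}.
\end{equation}
Then $\|\widehat{f_1}\|_\infty\ge x/H^2$ and $\|\widehat{f_2}\|_\infty\ge x/H^2$.
\end{proposition}

\begin{proof}
Interchanging the coordinates preserves the hypotheses, so it suffices to treat $f_1$. Put $Y:=x/H\ge H$, and write $\zeta=\mat abcd$. The pair $(b,d)$ determines $(a,c)$ modulo $\Z(b,d)$, and the pair $(a,d)$ determines the nonzero product $bc$. So each of these pairs determines $\zeta\in\cZ$ up to $\lesssim1$ choices. In particular, $|\cZ|\lesssim H^2$.

\medskip\noindent\emph{Step 1: differencing.}
Apply the Cauchy--Schwarz inequality in $v_2$ to \eqref{eq:corr}, extend the sum to all $v_2\in\Z$, and substitute $\bw=\zeta\bv$. Then $v_1=dw_1-bw_2$. Summing over $\zeta$ gives
\begin{equation}\label{eq:step1}
\sum_{|k|\le Y/\delta}\ \sum_{\zeta\in\cZ}\Big|\sum_{\bw}\overline{\Delta_kf_1(dw_1-bw_2)}\,\Delta_{ak}f_1(w_1)\Delta_{ck}f_2(w_2)\Big|\gtrsim H^2xY^2.
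\end{equation}
The restriction on $k$ holds because $\Delta_{ak}f_1=0$ for $|ak|>x$. Replace the absolute values by factors $\epsilon_{k,\zeta}$ of modulus $1$, and define
\[
D_k(v):=\1_{[1,x]}(v)\,\frac{\delta^{C}}{H^2Y}\sum_{\zeta\in\cZ}\epsilon_{k,\zeta}\sum_{dw_1-bw_2=v}\Delta_{ak}f_1(w_1)\Delta_{ck}f_2(w_2).
\]
The inner sum has at most $x/|b|+1\lesssim Y$ nonzero terms, so $D_k$ is $1$-bounded for a suitable absolute $C$. By \eqref{eq:step1}, $\sum_k\sum_v|D_k(v)|\gtrsim xY$. Hence there is a set $\mathcal K$ of $\gtrsim Y$ integers $|k|\le Y/\delta$ for which $\sum_v|D_k(v)|^2\gtrsim x$.

\medskip\noindent\emph{Step 2: a frequency independent of $\zeta$.}
Fix $k\in\mathcal K$, and write $D:=D_k$. We claim that $\|\widehat D\|_\infty\gtrsim x$. Put
\[
S_\zeta:=\sum_{\bw}\overline{D(dw_1-bw_2)}\,\Delta_{ak}f_1(w_1)\Delta_{ck}f_2(w_2).
\]
Inserting the definition of $D$ in one factor of $\sum_v|D(v)|^2$ gives $\sum_\zeta|S_\zeta|\gtrsim H^2xY$. By H\"older's inequality,
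\begin{equation}\label{eq:fourth}
\sum_{\zeta\in\cZ}|S_\zeta|^4\gtrsim H^2x^4Y^4.
\end{equation}
Apply the Cauchy--Schwarz inequality to $S_\zeta$ in $w_2$, and extend the sum to all $w_2\in\Z$. Since $b$ and $d$ are coprime, $dw_1$ meets each class modulo $b$ for $\lesssim Y$ values of $w_1\in[1,x]$. Thus
\[
|S_\zeta|^2\lesssim xY\sum_{|l|\le Y/\delta}\ \sum_{s\bmod b}\Big|\sum_{v\equiv s\bmod b}\Delta_{dl}D(v)\Big|.
\]
A second application gives $|S_\zeta|^4\lesssim x^3Y^2E(b,d)$, where
\[
E(b,d):=\sum_{l\in\Z}\ \sum_{s\bmod b}\Big|\sum_{v\equiv s\bmod b}\Delta_{dl}D(v)\Big|^2
=\sum_{l,l'\in\Z}\sum_v\Delta_{bl'}\Delta_{dl}D(v).
\]
This quantity is nonnegative for all nonzero $b$ and $d$. We may therefore sum it over all $b,d$ with absolute value in $[\delta H,H]$. Let $\lambda(h)$ be the number of such $b$ dividing $h$. Then \eqref{eq:fourth} gives
\[
x^3\lesssim\sum_vD(v)\sum_{|h|,|h'|\le x}\lambda(h)\overline{D(v+h)}\,\lambda(h')\overline{D(v+h')}\,D(v+h+h').
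\]
By Fourier inversion and Parseval's identity, the inner double sum has absolute value at most $\|\widehat D\|_\infty\sum_{|h|\le x}\lambda(h)^2$. This is $\lesssim x\|\widehat D\|_\infty$, by the divisor bound and $\lambda(0)^2\le4x$. The claim follows.

For each $k\in\mathcal K$, choose $\alpha_k$ with $|\widehat{D_k}(\alpha_k)|\gtrsim x$.

\medskip\noindent\emph{Step 3: separating $a$ from $d$.}
The definition of $D_k$ now gives
\[
\sum_{\zeta\in\cZ}\ \sum_{1\le w_2\le x}\Big|\sum_{\substack{w_1\\1\le dw_1-bw_2\le x}}\Delta_{ak}f_1(w_1)e(d\alpha_kw_1)\Big|\gtrsim H^2xY.
\]
Apart from $O(1)$ terms, $w_1$ runs over $y+1,\ldots,y+R$, where $R:=\lfloor x/|d|\rfloor\lesssim Y$ and $y$ is an integer. The endpoints of this range move by $b/d$ when $w_2$ increases by $1$. Since $|b/d|\ge\delta$, each $y$ arises from $\lesssim1$ values of $w_2$. The $O(1)$ terms are negligible if $C_1$ is large, because $Y\ge\delta^{-C_1}$.

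Only $O(x)$ values of $y$ contribute. We apply the Cauchy--Schwarz inequality, sum over $k\in\mathcal K$, and replace the sum over $\zeta$ by a sum over $(a,d)$. By pigeonholing, there is one value of $d$ for which
\begin{equation}\label{eq:step3}
\sum_{k\in\mathcal K}\ \sum_{|a|\le H}\ \sum_{y\in\Z}\Big|\sum_{l=1}^R\Delta_{ak}f_1(y+l)e(d\alpha_kl)\Big|^2\gtrsim HxY^3.
\end{equation}
Here positivity has allowed us to include every $|a|\le H$, and the frequency $d\alpha_k$ does not depend on $a$. The sum over $y$ equals
\[
\sum_{|h|<R}(R-|h|)e(d\alpha_kh)\int_0^1|\widehat{\Delta_hf_1}(\theta)|^2e(-ak\theta)\,d\theta.
\]
Summing the geometric series in $a$, we deduce from \eqref{eq:step3} that
\begin{equation}\label{eq:kernel}
\sum_{|h|<R}\int_0^1|\widehat{\Delta_hf_1}(\theta)|^2P(\theta)\,d\theta\gtrsim x^2Y,
\qquad P(\theta):=\sum_{|k|\le Y/\delta}\min\{3H,\|k\theta\|^{-1}\}.
\end{equation}

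By Dirichlet's theorem, $|\theta-s/r|\le1/(rY)$ for some reduced fraction $s/r$ with $r\le Y$. If $r>H$, then Vinogradov's standard estimate gives
\[
P(\theta)\ll\Big(\frac{Y}{\delta r}+1\Big)(H+r\log2r)\lesssim Y.
\]
By Parseval's identity, such $\theta$ contribute $\lesssim xY^2=x^2Y/H$ to \eqref{eq:kernel}. This is negligible if $C_1$ is large. The remaining $\theta$ have measure $O(H^2/x)$, and $P(\theta)\lesssim x$ everywhere. So for some $\theta$,
\[
\sum_{h\in\Z}|\widehat{\Delta_hf_1}(\theta)|^2\gtrsim x^3/H^3.
\]
As a function of $h$, the quantity $\widehat{\Delta_hf_1}(\theta)$ is the convolution of $f_1$ with a function of $\ell^2$ norm at most $x^{1/2}$. The left side is thus at most $x\|\widehat{f_1}\|_\infty^2$. Hence $\|\widehat{f_1}\|_\infty\gtrsim xH^{-3/2}$, which suffices if $C_1$ is large.
\end{proof}

\subsection{Removing the Thin Set}

\begin{lemma}\label{lem:inverse}
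There is an absolute constant $C_2\ge1$ with the following property. Suppose that $T=(2B)^n$ satisfies $\delta^{-C_2}\le T\le x^{1/4}$, and that $\Phi$ is $1$-bounded and supported on $\cC(x/T)$. If $|\cB(\cT^n\Phi;f_1,f_2)|\ge\delta x^2$, then $\|\widehat{f_i}\|_\infty\ge x/T^4$ for $i=1,2$.
\end{lemma}

\begin{proof}
Put $X:=x/T$, and fix a smooth compactly supported $\psi\ge\1_{[0,1]^2}$. We have
\[
\cB(\cT^n\Phi;f_1,f_2)=\sum_{\bw}\Phi(\bw)\sum_{\xi\in\cG^n}F(\xi\bw).
\]
The Cauchy--Schwarz inequality gives
\[
\sum_{\xi,\xi'\in\cG^n}|I(\xi,\xi')|\ge\delta^2T^4X^2,
\qquad I(\xi,\xi'):=\sum_{\bw}\psi(\bw/X)F(\xi\bw)\overline{F(\xi'\bw)}.
\]
There are at most $T^4$ pairs, and $I(\xi,\xi')\ll X^2$. So $\gg\delta^2T^4$ pairs satisfy $|I(\xi,\xi')|\ge\delta^2X^2/2$.

Put $\sigma:=\delta^{10}$ and $\zeta:=\xi'\xi^{-1}$. Discard the at most $\sigma^2T^4$ pairs with $d_\xi\le\sigma T$. Discard also the pairs for which an entry of $\zeta$ has absolute value at most $\sigma T^2$. To count these, note that each entry of $\zeta$ is, up to sign, the determinant of a row of $\xi$ and a row of $\xi'$. The rows lie in $[1,T]^2$. The number of $(z_1,\ldots,z_4)\in[1,T]^4$ with $|z_1z_2-z_3z_4|\le\sigma T^2$ is $O(\sigma^{1/2}T^4)$, because either $z_1\le\sigma^{1/2}T$ or $z_2$ is confined to an interval of length $2\sigma^{1/2}T$. An element $\mat abcd$ of $\cG^n$ is determined by its second row. It is determined up to $B$ choices by its first row, since $b<d\le(B+1)b$. In all, we discard $O(B^2\delta^5T^4)$ pairs, and $\gg\delta^2T^4$ remain.

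Suppose that a remaining pair gives a matrix $\zeta$ with second row $(\gamma_1,\gamma_2)$. Then $(\gamma_1y_\xi+\gamma_2)d_\xi=d_{\xi'}\in[1,T]$, so
\[
|y_\xi+\gamma_2/\gamma_1|\le\sigma^{-2}T^{-2}.
\]
The numbers $y_\xi$ are $T^{-2}$-separated, so each $\zeta$ arises from $O(\sigma^{-2})$ pairs. We therefore have $\gtrsim T^4$ distinct matrices $\zeta$, with entries of absolute value in $[\sigma T^2,T^2]$.

For each of them, write $\psi$ as a Fourier integral in $I(\xi,\xi')$ and substitute $\bv=\xi\bw$. This gives $\bu\in\R^2$ for which the left side of \eqref{eq:corr} is $\gg\delta^2x^2/T^2$. Proposition \ref{prop:inverse} now applies with $H=T^2$ and with a fixed power of $\delta$ in place of $\delta$.
\end{proof}

\subsection{Conclusion of the Bilinear Estimate}

\begin{proof}[Proof of Theorem \ref{thm:bilinear}]
Put $C_3:=8C_2+4$, $c_1:=1/(10C_3^2)$, and $\eps_0:=c_1\tau$. The function $\Psi:=\cT^n\Phi$ is $1$-bounded and supported on $\cC(x)$, so we may assume that $f_1$ and $f_2$ are supported on $[1,x]$.

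Suppose that $T^{-1/C_3}\le\delta\le T^{-c_1}$ and $|\cB(\Psi;f_1,f_2)|\ge\delta x^2$. We claim that $f_1$ can be replaced by $\1_{[1,x]}(v)e(\alpha v)$ for some $\alpha$, at the cost of replacing $\delta$ by $\delta^{C_3}$. Indeed, the function
\[
f(v_1):=\frac1x\sum_{v_2}\Psi(v_1,v_2)f_2(v_2)
\]
is $1$-bounded, and $\cB(\Psi;\overline f,f_2)=x\sum_v|f(v)|^2\ge\delta^2x^2$. Choose $n'\le n$ so that $T':=(2B)^{n'}$ lies in $[\delta^{-2C_2},\delta^{-2C_2-1}]$. By Corollary \ref{cor:bounded}, $\Psi=\cT^{n'}\Phi'$ with $\Phi'$ a $1$-bounded function supported on $\cC(x/T')$. Lemma \ref{lem:inverse}, with $\delta^2$ in place of $\delta$, gives $|\widehat f(\alpha)|\ge x/T'^4\ge\delta^{C_3}x$ for some $\alpha$. This is the claim. The same argument applies to $f_2$.

If the theorem fails, we apply the claim to $f_1$ with $\delta=T^{-c_1}$, and then to $f_2$ with $\delta=T^{-c_1C_3}$. This produces $\bth\in\R^2$ with
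\[
\Big|\sum_{\xi\in\cG^n}\widehat\Phi(\xi^{\mathsf T}\bth)\Big|=|\widehat\Psi(\bth)|\ge T^{19/10}X^2.
\]
Since $|\widehat\Phi|\le X^2$ and $|\cG^n|\le T^2$, the set
\[
\Xi:=\{\xi\in\cG^n:|\widehat\Phi(\xi^{\mathsf T}\bth)|\ge\tfrac12T^{-1/10}X^2\}
\]
has at least $\frac12T^{19/10}$ elements. The two-dimensional large sieve \cite{Huxley1} states that the sum of $|\widehat\Phi|^2$ over a $1/X$-separated subset of $(\R/\Z)^2$ is $O(X^2\sum_{\bv}|\Phi(\bv)|^2)$. So a maximal $1/X$-separated subset of $\{\xi^{\mathsf T}\bth:\xi\in\Xi\}$ has $O(T^{1/5})$ elements. It follows that there are $\xi'\in\Xi$ and $\gg T^{17/10}$ matrices $\xi\in\Xi$ with
\begin{equation}\label{eq:close}
\|(\xi-\xi')^{\mathsf T}\bth\|\le1/X.
\end{equation}

Only $O(T\log T)$ of these have $\det(\xi-\xi')=0$. For such a $\xi\ne\xi'$, the matrix $\xi'^{-1}\xi\in\Gamma$ has eigenvalue $1$ and is therefore unipotent. Hence
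\[
\xi-\xi'=k\,(\xi'\bw)(\bw^\perp)^{\mathsf T}
\]
for a nonzero integer $k$ and a primitive vector $\bw$, where $\bw^\perp:=(-w_2,w_1)$. Comparing entries gives $|k||\bw||\xi'\bw|\le T$. The shorter of $\bw$ and $\xi'\bw$, say $\bv$, then satisfies $|k||\bv|^2\le T$. There are $O(T\log T)$ such pairs $(k,\bv)$, and each gives at most two matrices $\xi$.

Thus some $\xi\in\Xi$ satisfies \eqref{eq:close} with $r:=|\det(\xi-\xi')|\in[1,2T^2]$. Multiplying \eqref{eq:close} by the adjugate matrix gives $\|r\bth\|\le2T/X$, and so $\|r\xi^{\mathsf T}\bth\|\le4T^2/X$. The point $\xi^{\mathsf T}\bth$ therefore satisfies \eqref{eq:major}. By hypothesis, $|\widehat\Phi(\xi^{\mathsf T}\bth)|\le X^2/T$, which contradicts $\xi\in\Xi$.
\end{proof}

\end{document}
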